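\documentclass{amsart}
\usepackage{amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\F{{\mathbb F}}
\def\K{{\mathbb K}}
\def\W{{\mathbb W}}
\def\A{{\mathcal A}}
\def\M{{\mathcal M}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cG{{\mathcal G}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\G{\Gamma}
\def\g{{\mathfrak g}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\Zhat{\widehat{\Z}}
\def\Zbar{\overline{Z}}
\def\Abar{\overline{\A}}
\def\Sp{{\mathrm{Sp}}}
\def\PSp{{\mathrm{PSp}}}
\def\GL{{\mathrm{GL}}}
\newcommand\End{\operatorname{End}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Jac{\operatorname{Jac}}
\newcommand\im{\operatorname{im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
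\newtheorem{bigtheorem}{Theorem}
\newtheorem{bigcorollary}[bigtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Monodromy of sub-families of universal curves]{Monodromy of Sub-Families of Universal Curves: the Optimal Codimension in Every Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g\ge 3$ and let $k$ be an algebraically closed field of characteristic $p\ge 0$. We show that a family of genus $g$ curves whose base dominates a subvariety of codimension at most $g-2$ of the moduli space has open monodromy on the full Tate module of its jacobian, the $p$-part included. The bound $g-2$ is optimal for every $g$ and $p$. The same statements hold for principally polarized abelian varieties. When $g\ge 5$ and $p>5$, the only families of curves of codimension $g-1$ whose monodromy is not open are families of coverings of elliptic curves.
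\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p\ge 0$. Fix integers $g\ge 2$, $n\ge 0$ and $m\ge 1$, with $m$ invertible in $k$. Write $\M_g[m]$ for the moduli stack over $k$ of smooth genus $g$ curves with level $m$ structure, and $\cC_g^n[m]$ for the $n$-fold fiber product of its universal curve. A morphism from a smooth variety $E$ to $\cC_g^n[m]$ gives a family of jacobians over $E$. When $p>0$, let $f$ be their generic $p$-rank and $E^o$ the open set where the $p$-rank is $f$. When $p=0$, set $f=0$ and $E^o=E$. The action on torsion points defines the monodromy representation
$$
\rho:\pi_1(E^o)\to \Sp_g(\Zhat')\times\GL_f(\Z_p),
\qquad \Zhat'=\prod_{\ell\ne p}\Z_\ell .
$$
Its first component factors through the surjection $\pi_1(E^o)\to\pi_1(E)$.

\begin{bigtheorem}
\label{thm:main}
Let $g\ge 3$ and let $D$ be a subvariety of $\cC_g^n[m]$ of codimension at most $g-2$. For every smooth variety $E$ that dominates $D$, the image of $\rho$ has finite index in $\Sp_g(\Zhat')\times\GL_f(\Z_p)$.
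\end{bigtheorem}

Thus every family of genus $g$ curves with at least $2g-1$ moduli has open monodromy. Double coverings of elliptic curves have $2g-2$ moduli, so the bound is optimal for all $g$ and $p$ (Section~\ref{sec:examples}). Theorem~\ref{thm:ppav} gives the same optimal bound for abelian varieties.

The case of divisors over $\C$ is the main theorem of Hain \cite{hain}. A Hodge theoretic form of it was obtained by Frediani, Ghigi and Pirola \cite{fgp}. In positive characteristic, Achter and Pries \cite{ap} determined the monodromy of the $p$-rank strata, and Luo and Watanabe \cite{lw} recently proved that the $\ell$-adic monodromy of every divisor is Zariski dense for $\ell\ne p$. Theorem~\ref{thm:main} extends the results of Hain and of Luo and Watanabe from codimension $1$ to codimension $g-2$. It also strengthens the conclusion of the latter to adelic openness, including the prime $p$.

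In positive characteristic we can say what happens in the next codimension.

\begin{bigtheorem}
\label{thm:border}
Let $p>0$ and $g\ge 2$. Suppose that the smooth variety $E$ dominates a subvariety of $\M_g[m]$ of codimension $g-1$, with geometric generic curve $C$. Then the image of $\rho$ is open if and only if $\End(\Jac C)=\Z$. When $g\ge 5$ and $p>5$, this holds if and only if $C$ does not cover an elliptic curve.
\end{bigtheorem}

The cohomological consequence drawn in \cite{hain} improves accordingly. Hain's statement is the case $c=1$, $k=\C$ of the following.

\begin{bigcorollary}
\label{cor:coho}
Let $m\ge 3$, $1\le c\le g-2$ and $\ell\ne p$. Let $\W$ be the lisse $\Q_\ell$-sheaf attached to a non-trivial irreducible representation of $\Sp_g$. If the complement of the open set $U\subseteq\cC_g^n[m]$ has codimension $\ge c$, then
$$
H^j(\cC_g^n[m],\W)\to H^j(U,\W)
$$
is bijective for $j<2c$ and injective for $j=2c$.
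\end{bigcorollary}

Theorem~\ref{thm:main} reduces, even when $p=0$, to the case $k=\overline{\F}_p$. The first step there is to show that the generic jacobian has no extra endomorphisms. Over $\C$, the bound $2g-2$ for families with extra endomorphisms and the study of the extremal families go back to Ciliberto, van der Geer and Teixidor i Bigas \cite{cg,cgt}. Their tool is multiplication of differentials. Luo and Watanabe adapted it to generically ordinary divisors in characteristic $p$. We apply the same idea to the whole of de Rham cohomology, which makes ordinarity unnecessary.

The main problem is to pass from endomorphisms to monodromy. The restrictions that Hodge theory places on monodromy groups fail in characteristic $p$ \cite{bultel}. For divisors, Luo and Watanabe construct a degeneration of toric rank one. We work instead with a deepest degeneration, of whatever rank. The existence of a degeneration, together with an estimate of $p$-adic slopes, forces the monodromy Lie algebra to be simple. A count of parameters at the deepest degeneration then produces more unipotent monodromy than any proper simple irreducible subalgebra of the symplectic algebra contains. This argument is formulated as a general criterion, Theorem~\ref{thm:open}.

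\bigskip

\noindent{\em Conventions:} Varieties and subvarieties are reduced and irreducible. The group $\Sp_g$ consists of $2g\times 2g$ matrices, and $\GL_0$ is trivial. Fundamental groups are \'etale and base points are omitted. The notation $\End$, applied to an abelian variety, refers to geometric endomorphisms. We write $\F$ for $\overline{\F}_p$. From now on $m\ge 3$, so that $\M_g[m]$ and the moduli space $\A_g[m]$ of principally polarized abelian varieties are smooth varieties. This loses nothing, as $E$ may be replaced by a finite \'etale covering.

\section{Setup and Statement of the Openness Theorem}

\subsection{Setup}
\label{sec:setup}
Let $Z$ be a subvariety of $\M_g[m]$ or $\A_g[m]$, and let $A$ be the abelian variety over its function field $K$. The {\em monodromy group} $\G(Z)$ is the image of the absolute Galois group of $K$ in $\Sp_g(\Zhat')\times\GL_f(\Z_p)$. Its projection to the factor at a prime $\ell$ is $\G_\ell(Z)$.

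The Satake compactification of the coarse space $\A_g$ is the disjoint union of the $\A_{g-r}$, $0\le r\le g$. For $Z\subseteq\A_g[m]$, let $\partial_rZ$ be the intersection of $\A_{g-r}$ with the closure of the image of $Z$. We consider three conditions on a closed subvariety $Z$ of $\A_g[m]$:
\begin{enumerate}
\item\label{h1} $\End A=\Z$;
\item\label{h2} $Z$ is not complete;
\item\label{h3} for $5\le r\le g$, each complete subvariety $Y$ of $\partial_rZ$ satisfies
$$\dim Y\le\dim Z-3r/2.$$
\end{enumerate}

\subsection{Examples}
Conditions (\ref{h2}) and (\ref{h3}) hold for all closed subvarieties of codimension $\le g-1$ in $\A_g[m]$, and for those of codimension $\le g-1$ in the closure of the jacobian locus (Proposition~\ref{prop:complete}). Over $\F$, condition (\ref{h1}) holds in both cases when the codimension is $\le g-2$ (Proposition~\ref{prop:end}).

\subsection{Statement of the Openness Theorem}

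\begin{theorem}
\label{thm:open}
Let $k=\F$. If a closed subvariety $Z$ of $\A_g[m]$ satisfies (\ref{h1}), (\ref{h2}) and (\ref{h3}), then $\G(Z)$ is open in $\Sp_g(\Zhat')\times\GL_f(\Z_p)$.
\end{theorem}

The proof is given in Section~\ref{sec:proof}.

\section{Algebraic and Geometric Preliminaries}

In this section $M$ is $\M_g[m]$ or $\A_g[m]$, and $Z$ is a subvariety of $M$.

\subsection{Dominant morphisms and specialization}
\label{sec:dominant}
Suppose that a normal variety $E$ dominates $Z$. The absolute Galois group of $k(E)$ surjects onto $\pi_1(E^o)$. It has open image in the absolute Galois group of $K$, because $k(E)/K$ is finitely generated. So the monodromy group of $E$ is open in $\G(Z)$.

Fix $\ell\ne p$. The compact $\ell$-adic Lie group $\G_\ell(Z)$ has open Frattini subgroup \cite[\S10.6]{serre}. Hence there is an integer $\nu$ such that
\begin{equation}
\label{eqn:frattini}
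\text{no proper closed subgroup of $\G_\ell(Z)$ has the same image mod $\ell^\nu$.}
\end{equation}

Choose a smooth dense open subset $Z^o$ of $Z$ on which the $p$-rank is constant. It has a model $X\subseteq M_R$ over a normal subring $R$ of $k$, finitely generated over $\F$ if $p>0$ and over $\Z[1/m\ell]$ if $p=0$. After localizing $R$, we may assume that $X$ is smooth over $R$, that its geometric fibers are irreducible of dimension $\dim Z$, and, if $p>0$, that the $p$-rank is constant on $X$. We call a geometric fiber $X_t$ over a closed point of $\Spec R$ a {\em specialization} of $Z$. The next lemma is standard; cf.\ \cite[8.18.2]{katz}.

\begin{lemma}
\label{lem:special}
Up to conjugation, $\G_\ell(X_t)\subseteq\G_\ell(Z)$ for all $t$, with equality for $t$ in a dense open set. If $p>0$, then also $\G(X_t)\subseteq\G(Z)$.
\end{lemma}

\begin{proof}
Let $\overline R$ be the integral closure of $R$ in $k$. Its fraction field $k_1$ is algebraically closed, and $X_{\overline R}$ is normal with the same function field as $X_{k_1}$. So both maps $\pi_1(X_k)\to\pi_1(X_{k_1})\to\pi_1(X_{\overline R})$ are surjective. The inclusions follow, since $X_t\to X$ factors through $X_{\overline R}$. Now consider the covering of $X$ that parametrizes bases of the $\ell^\nu$-torsion. The number of components of its geometric fibers over $\Spec R$ is constant on a dense open set. For $t$ in that set, $\G_\ell(X_t)$ and $\G_\ell(Z)$ have the same image mod $\ell^\nu$, and (\ref{eqn:frattini}) applies.
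\end{proof}

\subsection{Endomorphisms}
\label{sec:ks}
Let $k=\F$, let $c$ be the codimension of $Z$ in $M$, and let $L$ be a separable closure of $K$. For an abelian variety $B$ over $L$, set
$$
F_B=H^0(B,\Omega^1_{B/L})\subseteq H_B=H^1_{dR}(B/L).
$$
For each derivation $\xi$ of $L/k$, the Gauss--Manin connection induces a linear map $\theta_\xi:F_B\to H_B/F_B$. For a subspace $P$ of $F_B$, set $\theta(P)=\sum_\xi\theta_\xi(P)$. Every endomorphism of $B$ is defined over $L$. It acts horizontally on $H_B$ and preserves $F_B$.

When $B=A$ we omit the subscript. The polarization makes $H/F$ dual to $F$. The cotangent space of $M$ at the $L$-point $A$ is $\Sym^2F$ if $M=\A_g[m]$, and it is $H^0(C,\omega_C^2)$ if $M=\M_g[m]$ and $A=\Jac C$. In both cases the Kodaira--Spencer formula
$$
\langle\theta_\xi\alpha,\beta\rangle=\pm\langle\xi,\alpha\beta\rangle,
\qquad \alpha,\beta\in F,
$$
holds, in every characteristic (cf.\ \cite[III.9]{fc}). Since $Z$ is generically smooth, the annihilator $\cN$ of all the $\xi$ in the cotangent space has dimension $c$.

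\begin{lemma}
\label{lem:expand}
If $P$ and $Q$ are non-zero subspaces of $F$, then the span $PQ$ of their products has dimension at least $\dim P+\dim Q-1$. Consequently
$$
\dim\theta(P)\ge\min(g,\ \dim P+g-1-c).
$$
\end{lemma}

\begin{proof}
For curves, let $v$ be the order of vanishing at a point of $C(L)$. For abelian varieties, let $v$ be the lexicographic leading exponent with respect to a basis of $F$. In either case $v$ takes exactly $\dim S$ values on the non-zero elements of a subspace $S$. The set $v(PQ)$ contains $v(P)+v(Q)$, and in an ordered group this sum has at least $\dim P+\dim Q-1$ elements. For the second assertion take $Q=\theta(P)^\perp$. Then $PQ\subseteq\cN$, so either $Q=0$ or $\dim P+\dim Q-1\le c$.
\end{proof}

\begin{proposition}
\label{prop:end}
If $c\le g-2$, then $\End A=\Z$.
\end{proposition}

\begin{proof}
By the lemma, $\theta(F)=H/F$, and $\dim\theta(P)>\dim P$ whenever $0\ne P\ne F$. Let $\phi\in\End A$. It is integral over $\Z$, so it has an eigenvalue $\lambda\in k$ on $F$. The horizontal operator $\psi=\phi-\lambda$ induces a singular operator $u$ on $F$ and an operator $w$ on $H/F$, with $\theta_\xi u=w\theta_\xi$. If $u\ne0$, then
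$$
g=\dim\ker w+\dim\im w\ge\dim\theta(\ker u)+\dim\theta(\im u)\ge g+2.
$$
So $u=0$. Then $w$ kills $\theta(F)$, and so $w=0$. Thus $\psi(H)$ is a horizontal subspace contained in $F$. Such a subspace is killed by $\theta$, and is therefore zero. Hence $\phi$ acts on $H$ as the scalar $\lambda$.

Over an algebraic closure of $L$, the space $H$ is the Dieudonn\'e module of $A[p]$ \cite{oda}. Its Frobenius is non-zero, is $p$-linear and commutes with $\phi$, so $\lambda\in\F_p$. If $a\in\Z$ lifts $\lambda$, then $\phi-a$ kills the group scheme $A[p]$ and is therefore divisible by $p$. It follows that $(\End A)/p=\F_p$, so that $\End A$ has rank one.
\end{proof}

\subsection{Elements of square zero}
\label{sec:lie}
Let $V$ be a symplectic vector space over an algebraically closed field of characteristic zero, and let $\g\subseteq\mathfrak{sp}(V)$ be semi-simple. Suppose that $N\in\g$ has rank $r>0$ and that $N^2=0$. Include $N$ in an $\mathfrak{sl}_2$-triple of $\g$ with semi-simple element $h$. The eigenspace decompositions for $h$ have the form
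$$
V=V_1\oplus V_0\oplus V_{-1},\qquad \g=\g_2\oplus\dots\oplus\g_{-2},
$$
where $V_1=\im N$ and $V_1\oplus V_0=\ker N$.

\begin{lemma}
\label{lem:lie}
If $\g$ is simple, acts irreducibly on $V$, and is not $\mathfrak{sp}(V)$, then
$$
r\ge5\quad\text{and}\quad\dim\g_1+4\dim\g_2\le3r.
$$
\end{lemma}

\begin{proof}
The closure of the adjoint orbit of $N$ contains a highest root vector $N_0$. So $N_0^2=0$, and the rank $r_0$ of $N_0$ is at most $r$. The highest weight of $V$ therefore takes the value $1$ on the coroot $h_0$ of the highest root. The weights with this property are the fundamental weights in types $A$ and $C$, the vector and (half-)spin weights in types $B$ and $D$, and those of the representations of $E_6,E_7,F_4,G_2$ of dimensions $27,56,26,7$. Those that are symplectic, apart from the standard representation of a symplectic algebra, are listed below. Here $h^\vee$ is the dual Coxeter number.
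$$
\renewcommand\arraystretch{1.3}
\begin{array}{|l|l|c|c|}
\hline
\g & V & r_0 & h^\vee\\
\hline
A_{2j-1},\ j\ge3\text{ odd} & \Lambda^j & \binom{2j-2}{j-1} & 2j\\
B_s,\ s\ge5,\ s\equiv1,2\bmod4 & \text{spin} & 2^{s-2} & 2s-1\\
C_s,\ 3\le j\le s,\ j\text{ odd} & \Lambda^j_{\mathrm{prim}} &
 \binom{2s-2}{j-1}-\binom{2s-2}{j-3} & s+1\\
D_s,\ s\ge6,\ s\equiv2\bmod4 & \text{half-spin} & 2^{s-3} & 2s-2\\
E_7 & \text{dimension }56 & 12 & 18\\
\hline
\end{array}
$$
In the third row $r_0$ is the dimension of a fundamental representation of $C_{s-1}$ other than the standard one, so $r_0\ge2s-1$. In every row $r_0\ge5$ and $2h^\vee\le3r_0$.

The trace forms of $V$ and of the adjoint representation are proportional. Their values are $2r_0$ and $4h^\vee$ on $h_0$, and $2r$ and $2\dim\g_1+8\dim\g_2$ on $h$. Hence $\dim\g_1+4\dim\g_2=2h^\vee r/r_0\le3r$.
\end{proof}

\section{Moduli Spaces and their Compactifications}

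Throughout this section $k=\F$.

\subsection{Complete subvarieties}
We need two bounds that hold in every characteristic. A complete subvariety of $\A_g$ has dimension at most $\binom g2$ \cite[Thm.~15.1]{vdg}. For $g\ge2$, a complete subvariety of the moduli space $\M_g^c$ of curves of compact type has dimension at most $2g-3$. The second bound is due to Diaz and Looijenga; see \cite[Lem.~2.4]{fvdg}.

\begin{proposition}
\label{prop:complete}
Conditions (\ref{h2}) and (\ref{h3}) hold if $Z$ is a closed subvariety of $\A_g[m]$ of codimension $\le g-1$. They also hold if $Z$ is the closure of the image in $\A_g[m]$ of a subvariety of $\M_g[m]$ of codimension $\le g-1$.
\end{proposition}

\begin{proof}
Let $Y\subseteq\partial_rZ$ be complete, with $r\ge5$. In the first case $\dim Z>\binom g2$. So $Z$ is not complete, and
$$
\dim Y\le\binom{g-r}2\le\binom g2-\binom r2\le\dim Z-2r.
$$
In the second case $\dim Z\ge2g-2$ by Torelli's theorem. The period map $\M_g^c\to\A_g$ is proper, so a complete subvariety of its image is dominated by a complete subvariety of $\M_g^c$. Hence $Z$ is not complete. A point of $\partial_rZ$ is the jacobian of the normalization of a stable curve, so it lies in the image of $\M_{g-r}^c$ when $g-r\ge2$. When $g-r\le1$, the variety $Y$ is a point. In all cases $\dim Y\le2(g-r)\le\dim Z+2-2r\le\dim Z-3r/2$.
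\end{proof}

\subsection{Toroidal compactifications}
Fix $\ell\ne p$ and an isomorphism $\Z_\ell(1)\cong\Z_\ell$. Let $\Abar$ be a smooth projective toroidal compactification of $\A_g[m]$. We use the following properties \cite[III.7, IV.5.7, IV.6.7, V.2.3, V.5.8]{fc}.

\begin{enumerate}
\item[(a)] The boundary is a divisor with normal crossings, and the universal abelian scheme extends to a semi-abelian scheme $\cG$ over $\Abar$. There is a finite stratification of $\Abar$, with open stratum $\A_g[m]$, in which the closure of a stratum is a union of strata. \'Etale locally along a stratum $\Delta$ of codimension $s$, the boundary is $t_1\cdots t_s=0$ and $\Delta$ is $t_1=\dots=t_s=0$.

\item[(b)] Over $\Delta$, the scheme $\cG$ is an extension of a principally polarized abelian scheme by a split torus, of rank $r$ say. The abelian part defines a morphism $\Delta\to\A_{g-r}[m]$, compatible with the map to the Satake compactification. Its fiber over $B$ is a torus torsor over an abelian variety isogenous to $(B^\vee)^r$. The resulting affine map from the fiber to $(B^\vee)^r$ classifies the extension.

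\item[(c)] Consider the strict localization of $\Abar$ at a geometric point $x$ of $\Delta$. The rational Tate module $V$ of the generic fiber contains those of $\cG_x$ and of its torus, which we denote by $V^{\mathrm f}\supseteq V^{\mathrm t}$. Here $V/V^{\mathrm f}$ is dual to $V^{\mathrm t}$. The local monodromy factors through the Kummer quotient $\Z_\ell^s$ defined by $t_1,\dots,t_s$, and $(a_i)$ acts as $1+\sum a_iN_i$. The operators $N_i:V/V^{\mathrm f}\to V^{\mathrm t}$ are given by the quadratic forms that generate the cone of $\Delta$. They are linearly independent, and $\sum a_iN_i$ has rank $r$ when the $a_i$ are positive integers.
\end{enumerate}

Let $Z$ be a closed subvariety of $\A_g[m]$. Put $V=T_\ell A\otimes\overline\Q_\ell$, and let $\g\subseteq\mathfrak{sp}(V)$ be the Lie algebra of the Zariski closure of $\G_\ell(Z)$. It is semi-simple by Deligne's theorem \cite[3.4.12, 1.3.9]{weil2}. The next result says that the moduli of $Z$ are accounted for by unipotent monodromy, up to a complete family at the boundary.

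\begin{proposition}
\label{prop:count}
If $Z$ is not complete, then there are an element $N\in\g$ of square zero and rank $r>0$, and a complete subvariety $Y$ of $\partial_rZ$, such that
$$
\dim Z\le\dim Y+\tfrac12\dim\g_1+\dim\g_2,
$$
where the grading is the one associated to $N$ in Section~\ref{sec:lie}.
\end{proposition}

\begin{proof}
Let $\Zbar$ be the normalization of the closure of $Z$ in $\Abar$. Choose a stratum $\Delta$ of least dimension that meets its image. This is a boundary stratum, so its toric rank $r$ is positive. By minimality, the inverse image $T$ of $\Delta$ in $\Zbar$ is closed, hence complete. Take a component of $T$ of largest dimension. Let $Y$ be its image in $\A_{g-r}$, and let $S$ be a component of a non-empty fiber of its map to $\A_{g-r}[m]$, lying over the point $B$. Both $Y$ and $S$ are complete, $Y\subseteq\partial_rZ$, and
$$
\dim T\le\dim Y+\dim S.
$$
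We will show that $\dim Z-\dim T\le\dim\g_2$ and that $2\dim S\le\dim\g_1$.

Let $O$ be the strict henselization of $\Zbar$ at the generic point $\eta$ of $S$. It is a normal noetherian domain in which $t_1,\dots,t_s$ are non-zero non-units. To each height one prime $\mathfrak q$ of $O$ that contains $t_1\cdots t_s$, attach the vector $a_{\mathfrak q}=(\operatorname{ord}_{\mathfrak q}t_i)\in\Z^s$. By (c), inertia at $\mathfrak q$ contributes the element $N_{\mathfrak q}=\sum_i(\operatorname{ord}_{\mathfrak q}t_i)N_i$ to $\g$. Set $N=\sum_{\mathfrak q}N_{\mathfrak q}$. Every $N_i$ occurs in $N$ with a positive coefficient, so $\im N=V^{\mathrm t}$ and $\ker N=V^{\mathrm f}$. Each $N_{\mathfrak q}$ kills $V^{\mathrm f}$ and has image in $V^{\mathrm t}$, so it lies in $\g_2$. The rank $e$ of the set of vectors $a_{\mathfrak q}$ is therefore at most $\dim\g_2$.

Since $O$ is normal, the lattice $\Lambda=\{u\in\Z^s:t^u\in O^\times\}$ is the annihilator of the $a_{\mathfrak q}$. It is a direct summand of corank $e$. Choose a projection $\pi:\Z^s\to\Lambda$ and set $t_i'=t_i/t^{\pi(\epsilon_i)}$, where $(\epsilon_i)$ is the standard basis. Each $t_i'$ is a unit multiple of $t_i$, and $(t')^u=1$ for $u\in\Lambda$. On a small connected \'etale neighbourhood $Z'$ of $\eta$, the $t_i'$ define a morphism $Z'\to\mathbb A^s$. Its image lies in the closure of a torus of dimension $e$, and its fiber over $0$ is the inverse image of $T$, which is non-empty. The theorem on the dimension of fibers gives
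$$
\dim T\ge\dim Z-e\ge\dim Z-\dim\g_2.
$$

Next consider the decomposition group at $\eta$. It acts on $V^{\mathrm f}$ through its quotient, the absolute Galois group of $k(S)$. Over $S$, the scheme $\cG$ is an extension of the constant abelian variety $B$ by a split torus. So the decomposition group acts trivially on $V^{\mathrm t}$, on $V^{\mathrm f}/V^{\mathrm t}$ and on $V/V^{\mathrm f}$, and the logarithms of its elements lie in $\g_1\oplus\g_2$. Restriction to $V^{\mathrm f}$ kills $\g_2$. Up to sign, it sends these logarithms onto the image of the Kummer homomorphism
$$
\kappa_\ast:\pi_1(\widetilde S)\to T_\ell(B^\vee)^r=\Hom(T_\ell B,\Z_\ell^r).
$$
Here $\widetilde S$ is the normalization of $S$, and $\kappa:\widetilde S\to(B^\vee)^r$ classifies the extension.

By (b), $\kappa$ is affine. It is also proper, hence finite. So the abelian subvariety $B'$ generated by the differences of points of its image has dimension at least $\dim S$. For large $j$, a translate of the sum of $j$ copies of $\kappa$ maps $\widetilde S^j$ onto $B'$. Since $\widetilde S$ is complete, $\pi_1(\widetilde S^j)=\pi_1(\widetilde S)^j$. It follows that the image of $\kappa_\ast$ is open in $T_\ell B'$. Therefore $\dim\g_1\ge2\dim B'\ge2\dim S$.
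\end{proof}

\section{Monodromy Theorems}

In this section we deduce the main results from Theorem~\ref{thm:open}.

\subsection{Curves}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The fibers of $\cC_g^n[m]\to\M_g[m]$ have dimension $n$. So the closure $Z$ of the image of $D$ in $\M_g[m]$ has codimension $\le g-2$. By Section~\ref{sec:dominant}, it suffices to show that $\G(Z)$ is open.

Suppose that $k=\F$. By Propositions~\ref{prop:end} and \ref{prop:complete}, the closure of the image of $Z$ in $\A_g[m]$ satisfies the hypotheses of Theorem~\ref{thm:open}. It is dominated by $Z$, so $\G(Z)$ is open.

For general $k$, apply this to a specialization of $Z$. When $p>0$, Lemma~\ref{lem:special} completes the proof. When $p=0$, it shows that $\G_\ell(Z)$ is Zariski dense in $\Sp_g$. We may then assume that $k=\C$, so that $\G(Z)$ is the closure of a finitely generated, Zariski dense subgroup of $\Sp_g(\Z)$. As in Hain's treatment of genus $4$, the strong approximation theorem of \cite{mvw} implies that this closure is open in $\Sp_g(\Zhat)$.
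\end{proof}

\subsection{Abelian varieties}

\begin{theorem}
\label{thm:ppav}
Let $k$ be any algebraically closed field and let $g\ge3$. If a smooth variety $E$ dominates a subvariety of $\A_g[m]$ of codimension at most $g-2$, then the image of $\pi_1(E^o)$ is open in $\Sp_g(\Zhat')\times\GL_f(\Z_p)$.
\end{theorem}

\begin{proof}
Lemma~\ref{lem:special} and Propositions~\ref{prop:end} and \ref{prop:complete} were proved for $\A_g[m]$ as well. So the preceding argument applies unchanged.
\end{proof}

\subsection{Codimension $g-1$}
Let $k=\F$ and let $Z\subseteq\M_g[m]$ have codimension $g-1$. We use the notation of Section~\ref{sec:ks}. Lemma~\ref{lem:expand} now gives only $\dim\theta(P)\ge\dim P$, and we must study equality. The first half of the next proof is a case of the linear analogue of Vosper's theorem; cf.\ \cite{bsz}.

\begin{lemma}
\label{lem:critical}
If $g\ge5$ and $p>5$, then no subspace $P$ of $F$ satisfies
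$$2\le\dim P=\dim\theta(P)\le g-2.$$
\end{lemma}

\begin{proof}
Suppose that $P$ does, and set $Q=\theta(P)^\perp$. Their dimensions $a$ and $b$ are at least $2$ and have sum $g$. By Lemma~\ref{lem:expand}, $PQ=\cN$ has dimension $a+b-1$. From here on $P$ and $Q$ play symmetric roles, so we assume that $b\ge a$. Then $b\ge3$.

Let $v$ be the order at a point of $C(L)$. Then $v(PQ)=v(P)+v(Q)$ has $a+b-1$ elements, which forces $v(P)$ and $v(Q)$ to be arithmetic progressions with the same difference. The elements of $P$ with the two largest orders span a plane $P_2=\alpha_0\langle1,x\rangle$, where $x\in L(C)$ is non-constant. Only the $b+1$ largest orders in $v(PQ)$ can occur in $P_2Q$, so $\dim(Q+xQ)\le b+1$.

Let $S$ be a space of rational differentials of finite dimension $s>0$. As $x$ is transcendental over $L$, we have $\dim(S+xS)\ge s+1$. If equality holds, then $S=\gamma\langle1,x,\dots,x^{s-1}\rangle$ for some $\gamma$. This follows by induction, because for $s>1$ the space $S'=S\cap x^{-1}S$ has dimension $s-1$ and satisfies $S'+xS'=S$. Hence $Q=\beta\langle1,\dots,x^{b-1}\rangle$. Now $PQ=\beta P\langle1,x\rangle^{b-1}$, and each multiplication by $\langle1,x\rangle$ raises the dimension. So $\dim(P+xP)=a+1$, and $P=\alpha\langle1,\dots,x^{a-1}\rangle$.

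Let $d$ be the degree of $x:C\to\P^1$. Since $\beta$ and $\beta x^{b-1}$ are regular, $\operatorname{div}\beta\ge(b-1)(x)_\infty$. Thus $(b-1)d\le2g-2\le4b-2$, which gives $d\le5<p$. In particular $x$ is separable. Let $R_x$ be its ramification divisor. Since $b\ge3$, the product $\beta\,dx$ lies in $H^0(C,\omega_C^2(-R_x))$.

Each derivation $\xi$ of $L/k$ extends to a derivation of $L(C)$ that kills $x$, and this extension has poles bounded by $R_x$. So the Kodaira--Spencer class of $\xi$ vanishes in $H^1(C,T_C(R_x))$. By Serre duality, $\beta\,dx\in\cN=PQ$. Therefore $\alpha=dx/\varphi(x)$ for some polynomial $\varphi$. The trace of $\alpha$ is then $d$ times $dx/\varphi(x)$, a non-zero regular differential on $\P^1$. This is impossible.
\end{proof}

\begin{proposition}
\label{prop:elliptic}
If $g\ge5$, $p>5$ and $\End A\ne\Z$, then $A$ has an elliptic isogeny factor.
\end{proposition}

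\begin{proof}
A {\em Kronecker module} is a pair of finite dimensional $L$-vector spaces together with linear maps $\theta_\xi$ from the first to the second. Call it {\em balanced of rank $a$} if both spaces have dimension $a$ and $\dim\theta(P)\ge\dim P$ for all $P$. These are the semi-stable modules of slope zero, so they form an abelian category of finite length \cite{king}. A submodule of a balanced module is balanced if its two spaces have the same dimension.

An abelian variety $B$ over $L$ gives the Kronecker module $\cK(B)=(F_B,H_B/F_B)$. This contravariant functor is exact on short exact sequences of abelian varieties, since the Lie algebra functor and duality are. The module $\cK(A)$ is balanced. By Lemma~\ref{lem:critical}, its proper non-zero balanced submodules have rank $1$ or $g-1$. The quotient of $A$ by a proper non-zero abelian subvariety therefore has dimension $1$ or $g-1$. This proves the result unless $A$ is simple.

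Suppose that $A$ is simple. Then $(\End A)\otimes\Q$ contains a number field $\K$ of degree $d\ge2$. We claim that every composition factor of $\cK(A)$ has rank at most $g/d$. Granting this, the first term of rank $\ge2$ in a composition series has rank at most $1+\lfloor g/2\rfloor\le g-2$, a contradiction.

Let $\cO$ be the ring of integers of a Galois closure $\K'$ of $\K$. The abelian variety $A\otimes_\Z\cO$ is a power of $A$. The idempotents of $\K\otimes\K'\cong(\K')^d$ define a filtration of it by $\cO$-stable abelian subvarieties. Each successive quotient $B$ has dimension $g[\K':\Q]/d$, because the rational Tate module of $A$ is free over $\K\otimes\Q_\ell$. By exactness, each $\cK(B)$ is balanced, and it suffices to bound the ranks of its composition factors.

If $U\subseteq H_B$ is horizontal, then $\operatorname{gr}U=(U\cap F_B,\,U/(U\cap F_B))$ is a submodule of $\cK(B)$. So $\dim(U\cap F_B)\le\frac12\dim U$. For $\phi\in\cO\otimes k$, apply this to $\ker\phi$ to obtain
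$$
\dim(\im\phi\cap F_B)\ge\dim F_B-\dim(\ker\phi\cap F_B)\ge\tfrac12\dim\im\phi.
$$
Since $\im\phi$ is also horizontal, equality holds, and $\operatorname{gr}(\im\phi)$ is balanced.

Over an algebraic closure $\overline L$, the first crystalline cohomology of $B$ is torsion free over $\cO\otimes W(\overline L)$, which is a product of discrete valuation rings. Its rank is constant, because elements of $\cO$ act with rational characteristic polynomials. So it is free, and its reduction $H_B\otimes\overline L$ is free of rank $2g/d$ over $\cO\otimes\overline L$. Finally, all ideals of $\cO\otimes k$ are principal. A maximal chain of ideals $(\phi_j)$ therefore yields a filtration of $\cK(B)$ by balanced submodules $\operatorname{gr}(\im\phi_j)$ whose successive quotients have rank $g/d$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:border}]
Let $Z$ be the closed subvariety dominated by $E$. An endomorphism commutes with an open subgroup of $\G_\ell(Z)$. So Zariski density of $\G_\ell(Z)$ implies that $\End(\Jac C)=\Z$, which in turn implies that $C$ covers no elliptic curve. When $k=\F$, the remaining implications follow from Theorem~\ref{thm:open} and Propositions~\ref{prop:complete} and \ref{prop:elliptic}.

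For general $k$, let $Z_1$ be the closure of the image of $Z$ in the moduli space over $\F$. If $\dim Z_1=2g-2$, then $Z=Z_1\otimes_\F k$, and we are reduced to the previous case. Otherwise $\dim Z_1\ge2g-1$, and we show that $\G(Z)$ is open. The model $X$ of Section~\ref{sec:dominant} is a normal variety over $\F$ that dominates $Z_1$. Its $\ell$-adic monodromy group is therefore Zariski dense, by Theorem~\ref{thm:main}. It contains $\G_\ell(Z)$, the monodromy group of the geometric generic fiber of $X\to\Spec R$, as a normal subgroup. This subgroup is infinite, by Lemma~\ref{lem:special} and by Propositions~\ref{prop:complete} and \ref{prop:count} applied to a specialization. So $\G_\ell(Z)$ is Zariski dense. By Lemma~\ref{lem:special}, so is $\G_\ell(X_t)$ for some $t$. The case $k=\F$ shows that $\G(X_t)$ is open, and hence so is $\G(Z)$.
\end{proof}

\section{Cohomological Applications}

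\begin{proof}[Proof of Corollary~\ref{cor:coho}]
We follow Hain's argument. Put $X=\cC_g^n[m]$ and $T=X-U$. By purity, $H^j_T(X,\W)=0$ for $j<2c$, and
$$
H_T^{2c}(X,\W)\cong\bigoplus_\alpha H^0(T_\alpha^o,\W)(-c),
$$
where the $T_\alpha^o$ are smooth dense open subsets of the components of $T$ of codimension $c$. Theorem~\ref{thm:main} shows that each $T_\alpha^o$ has Zariski dense monodromy, so each summand is zero. The long exact sequence of cohomology with supports gives the result.
\end{proof}

\section{Proof of the Openness Theorem}
\label{sec:proof}

Let $Z$ be as in Theorem~\ref{thm:open}. Fix $\ell\ne p$, put $V=T_\ell A\otimes\overline\Q_\ell$, and let $G$ be the identity component of the Zariski closure of $\G_\ell(Z)$. Its Lie algebra is $\g$. Choose a smooth dense open subset $Z^o$ of $Z$ with constant Newton polygon, and a model $Z^o_0$ of it over a finite field $\F_q$.

\subsection{The monodromy algebra is simple}

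Let $G^{\mathrm{ar}}$ be the identity component of the Zariski closure of the image of $\pi_1(Z_0^o)$ in $\GL(V)$. By the theorem of Zarhin and Mori, the rational Tate module of an abelian variety over a finitely generated field of characteristic $p$ is semi-simple, and its commutant is spanned by endomorphisms; see \cite{zarhin}, which includes $p=2$. So condition (\ref{h1}) implies that $G^{\mathrm{ar}}$ acts irreducibly. It is therefore reductive with scalar center. The Galois group of $\F_q$ is abelian, so $G$ contains the derived group of $G^{\mathrm{ar}}$. As $G\subseteq\Sp(V)$, the two are equal. Thus $G$ acts irreducibly and $G^{\mathrm{ar}}\subseteq\mathbb G_m\cdot G$.

The use of slopes to constrain tensor decompositions is familiar from work on the Mumford--Tate conjecture \cite{pink}. Below we combine it with the argument of Deligne's integrality theorem \cite{sga7}.

\begin{proposition}
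\label{prop:simple}
The Lie algebra $\g$ is simple.
\end{proposition}

\begin{proof}
We first pass to a curve. By (\ref{h2}), the boundary of the projective variety $\Zbar$ is a non-empty divisor. Let $U$ be the intersection of $Z^o$ with a general one-dimensional linear section of $\Zbar$. By Bertini's theorem \cite[6.3]{jouanolou}, the linear section is irreducible and $U$ is smooth. By the same theorem, the connected covering of $Z^o$ that trivializes the $\ell^\nu$-torsion stays connected over $U$. So $\G_\ell(U)=\G_\ell(Z)$ by (\ref{eqn:frattini}). The linear section meets the boundary. Hence $U$ is affine, and the abelian scheme has bad semi-stable reduction at some point $\infty$ of its smooth completion.

Replace $U$ by a finite \'etale covering and enlarge $\F_q$. We may then assume that $U$ has a model $U_0$ over $\F_q$, that $\infty$ is rational, and that $\pi_1(U_0)$ acts through $G^{\mathrm{ar}}$. The logarithm of the local monodromy at $\infty$ is a non-zero element of $\g$. Choose a simple ideal $\fa$ in which it has a non-zero component $N_\fa$. Write $\g=\fa\oplus\fb$, and correspondingly $V=V'\otimes V''$. We must show that $\fb=0$.

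The adjoint action on $\fa$ defines a lisse sheaf $\cL$ on $U_0$. It is geometrically irreducible, of rank $>1$, and has trivial determinant. Let $\Phi_x$ be the geometric Frobenius at a closed point $x$. For a valuation $v$ of $\overline\Q\subset\overline\Q_\ell$ over $p$, normalized by $v(q)=1$, the {\em slope} of an eigenvalue $\gamma$ of $\Phi_x$ is $v(\gamma)/\deg x$. The characteristic polynomials of the $\Phi_x$ on $\cL$ have coefficients in one number field \cite[VII.6]{lafforgue}, so only finitely many $v$ need be considered. For each $v$, the slopes of $\cL$ are the same at all but finitely many $x$. This is \cite[Thm.~1.3.3]{dk}, which rests on Abe's crystalline companions. After shrinking $U_0$, we may therefore assume that, for every $v$, the least slope $-\sigma_v$ of $\cL$ is independent of $x$.

We claim that $\sigma_v\ge1$. Since $H_c^0(U,\cL)$ and $H_c^2(U,\cL)$ vanish, the trace formula reads
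$$
\det\big(1-\Phi t\mid H_c^1(U,\cL)\big)
=\prod_x\det\big(1-\Phi_xt^{\deg x}\mid\cL\big)^{-1}.
$$
The coefficient of $t^j$ on the right is algebraic and has valuation at least $-j\sigma_v$. So every eigenvalue of $\Phi$ on $H_c^1(U,\cL)$ has valuation at least $-\sigma_v$. Since $H^0(U,\cL)=0$, the inertia invariants of $\cL$ at $\infty$ inject into $H_c^1(U,\cL)$. They contain $N_\fa$, on which geometric Frobenius acts by $q^{-1}$. Hence $-1\ge-\sigma_v$, as claimed.

The eigenvalues of $\Phi_x$ on $\End V$ are quotients of two Frobenius eigenvalues of the abelian variety $A_x$, so their slopes lie in $[-1,1]$. We have $\End V=\End V'\otimes\End V''$, and the slopes of each factor are symmetric about $0$. The first factor contains $\fa$, so it has a slope $\le-1$. All slopes of $\End V''$ are therefore zero, for all $x$ and $v$.

Thus the eigenvalues of $\Phi_x$ on $\End V''$ are units above $p$. Being quotients of Weil numbers of the same weight, they are also units at the other finite places and have absolute value $1$ at the infinite places. So they are roots of unity. They have degree at most $(2g)^2$ over $\Q$, so their orders divide an integer $e$ independent of $x$. By Chebotarev's theorem and Zariski density, the $e$th power of every element of $G$ acts unipotently on $\fb\subseteq\End V''$. A maximal torus of $G$ then acts trivially on $\fb$, so $\fb=0$.
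\end{proof}

\subsection{Zariski density}

Suppose that $\g\ne\mathfrak{sp}(V)$. Take $N$, $r$ and $Y$ as in Proposition~\ref{prop:count}. Lemma~\ref{lem:lie} applies by Proposition~\ref{prop:simple}. It gives $r\ge5$ and, since $\g_2\ne0$,
$$
\dim Z-\dim Y\le\tfrac12\dim\g_1+\dim\g_2
<\tfrac12(\dim\g_1+4\dim\g_2)\le3r/2.
$$
This contradicts (\ref{h3}). So $\G_\ell(Z)$ is Zariski dense in $\Sp_g$ for every $\ell\ne p$.

\begin{lemma}
The group $\G_p(Z)$ is Zariski dense in $\GL_f$.
\end{lemma}

\begin{proof}
Assume that $f>0$. Let $\cD$ be the convergent $F$-isocrystal on $Z_0^o$ given by the first crystalline cohomology of the abelian scheme. It comes from an overconvergent $F$-isocrystal $\cD^\dagger$ \cite{etesse}, whose Frobenius characteristic polynomials are those of the first $\ell$-adic cohomology. Write $G(\cD)\subseteq G(\cD^\dagger)$ for the Tannakian groups of the underlying isocrystals. We use three results.
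\begin{enumerate}
\item[(i)] The connected geometric monodromy group of a semi-simple overconvergent $F$-isocrystal over a finite field agrees, after extension of scalars, with that of a semi-simple $\ell$-adic companion \cite{pal,dadd1}.
\item[(ii)] The group $G(\cD)$ is the stabilizer in $G(\cD^\dagger)$ of the slope filtration \cite[Thm.~1.1.1]{dadd2}.
\item[(iii)] The Tannakian group of a unit-root isocrystal agrees, after extension of scalars, with the Zariski closure of the geometric monodromy of the associated $p$-adic representation \cite[\S3]{crew}.
\end{enumerate}
By (i), the semi-simplification of $\cD^\dagger$ has connected monodromy group $\Sp_g$. It has rank $2g$, so it is irreducible and equals $\cD^\dagger$. The polarization then shows that $G(\cD^\dagger)=\Sp_g$. The slope filtration is a self-dual flag whose first term is the unit-root part, of rank $f$. Its stabilizer in $\Sp_g$ acts on this term through all of $\GL_f$. The unit-root part corresponds to the dual of $T_pA\otimes\Q_p$, so (ii) and (iii) give the result.
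\end{proof}

\subsection{Proof of Theorem~\ref{thm:open}}

Write $\G=\G(Z)$ and $\G_\ell=\G_\ell(Z)$. By Zariski density, the Lie algebra of the $\ell$-adic Lie group $\G_\ell$ is an ideal of $\mathfrak{sp}_g$, or of $\mathfrak{gl}_f$ when $\ell=p$. It is not contained in the Lie algebra of a proper algebraic subgroup. All ideals of these two algebras are algebraic, so every $\G_\ell$ is open.

Cadoret, Hui and Tamagawa \cite[Thms.~1.1, 1.2]{cht} show that, after a finite \'etale covering and for large $\ell$, the geometric monodromy of a smooth proper family has hyperspecial inverse image in the simply connected covering of its Zariski closure. Since $\Sp_g$ is simply connected, $\G_\ell$ contains a maximal compact subgroup of $\Sp_g(\Q_\ell)$. So $\G_\ell=\Sp_g(\Z_\ell)$ for large $\ell$.

It remains to apply the usual Goursat argument. There is a finite set of primes $\Sigma\supseteq\{2,3,p\}$ with the following property. For $\ell\notin\Sigma$, we have $\G_\ell=\Sp_g(\Z_\ell)$, and the simple group $\PSp_g(\F_\ell)$ is not a composition factor of $\G_{\ell'}$ for any $\ell'\ne\ell$. For such $\ell$, it is not a composition factor of the image of $\G$ in $\prod_{\ell'\ne\ell}\G_{\ell'}$ either. By Goursat's lemma, $\G\cap\Sp_g(\Z_\ell)$ surjects onto $\PSp_g(\F_\ell)$. As $\ell\ge5$, no proper closed subgroup of $\Sp_g(\Z_\ell)$ does so. Hence $\G$ contains $\prod_{\ell\notin\Sigma}\Sp_g(\Z_\ell)$.

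For each $\ell\in\Sigma$ choose an open pro-$\ell$ subgroup $P_\ell$ of $\G_\ell$. The group $\G\cap\prod_{\ell\in\Sigma}P_\ell$ is open in the projection of $\G$ to the factors in $\Sigma$. It is pronilpotent, so it is the product of its projections to the $P_\ell$, each of which is open. Therefore $\G$ is open. \qed

\section{Counterexamples}
\label{sec:examples}

The codimension bounds in Theorems~\ref{thm:main} and \ref{thm:ppav} cannot be raised, whatever the genus and the characteristic.

\begin{example}
Consider separable double coverings of genus $g$ of an elliptic curve $B$. When $p\ne2$, one may choose the $2g-2$ branch points freely. When $p=2$, take Artin--Schreier coverings with $g-1$ branch points, given at each of them by $y^2+y=a/t$, where $t$ is a local parameter and $a\in k^\times$. Distinct $a$ give distinct local extensions. All such local data are realized globally, because $H^2(B,\Z/2)=0$. The different has degree $2g-2$, so the genus is $g$.

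In both cases the coverings of $B$ depend on $2g-2$ parameters. Varying $B$ adds one parameter, and translations remove one. A curve of genus $g$ has only finitely many involutions. So we obtain a subvariety of $\M_g[m]$ of dimension $2g-2$, that is, of codimension $g-1$. An open subgroup of its monodromy group preserves the Tate module of $B$, so the monodromy is not Zariski dense. Its inverse image gives an example in $\cC_g^n[m]$.
\end{example}

\begin{example}
The image of $\A_1[m]\times\A_{g-1}[m]$ has codimension $g-1$ in $\A_g[m]$, and its monodromy is not Zariski dense. It satisfies conditions (\ref{h2}) and (\ref{h3}) of Section~\ref{sec:setup}, but not (\ref{h1}).
\end{example}

\section{Discussion}

The last assertion of Theorem~\ref{thm:border} fails in genus $2$, where jacobians with real multiplication have $2g-2$ moduli. For $g\ge3$, it is not decided here when $g\le4$ or $p\le5$. These restrictions enter only through Lemma~\ref{lem:critical} and Proposition~\ref{prop:elliptic}. They play no role in Theorem~\ref{thm:main}.

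Like Hain's theorem, the results above concern the profinite symplectic representation. They make no claim about discrete monodromy groups over $\C$. For the mapping class group, the range of Theorem~\ref{thm:main} would be too large: the hyperelliptic locus has codimension $g-2$, and its monodromy has infinite index in that group.

\begin{thebibliography}{99}

\bibitem{ap} J.~Achter, R.~Pries: {\em Monodromy of the $p$-rank strata of the moduli space of curves}, Int. Math. Res. Not. (2008).

\bibitem{bsz} C.~Bachoc, O.~Serra, G.~Z\'emor: {\em An analogue of Vosper's theorem for extension fields}, Math. Proc. Cambridge Philos. Soc. 163 (2017).

\bibitem{bultel} O.~B\"ultel: {\em Construction of abelian varieties with given monodromy}, Geom. Funct. Anal. 15 (2005).

\bibitem{cht} A.~Cadoret, C.-Y.~Hui, A.~Tamagawa: {\em Geometric monodromy -- semisimplicity and maximality}, Ann. of Math. 186 (2017).

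\bibitem{cg} C.~Ciliberto, G.~van der Geer: {\em Subvarieties of the moduli space of curves parametrizing Jacobians with non-trivial endomorphisms}, Amer. J. Math. 114 (1992).

\bibitem{cgt} C.~Ciliberto, G.~van der Geer, M.~Teixidor i Bigas: {\em On the number of parameters of curves whose Jacobians possess nontrivial endomorphisms}, J. Algebraic Geom. 1 (1992).

\bibitem{crew} R.~Crew: {\em $F$-isocrystals and their monodromy groups}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992).

\bibitem{dadd1} M.~D'Addezio: {\em The monodromy groups of lisse sheaves and overconvergent $F$-isocrystals}, Selecta Math. 26 (2020).

\bibitem{dadd2} M.~D'Addezio: {\em Parabolicity conjecture of $F$-isocrystals}, Ann. of Math. 198 (2023).

\bibitem{sga7} P.~Deligne: {\em Th\'eor\`eme d'int\'egralit\'e}, appendix to Expos\'e XXI of SGA 7 II, Lecture Notes in Math. 340, Springer, 1973.

\bibitem{weil2} P.~Deligne: {\em La conjecture de Weil, II}, Publ. Math. IH\'ES 52 (1980).

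\bibitem{dk} V.~Drinfeld, K.~Kedlaya: {\em Slopes of indecomposable $F$-isocrystals}, Pure Appl. Math. Q. 13 (2017).

\bibitem{etesse} J.-Y.~\'Etesse: {\em Descente \'etale des $F$-isocristaux surconvergents et rationalit\'e des fonctions $L$ de sch\'emas ab\'eliens}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002).

\bibitem{fvdg} C.~Faber, G.~van der Geer: {\em Complete subvarieties of moduli spaces and the Prym map}, J. Reine Angew. Math. 573 (2004).

\bibitem{fc} G.~Faltings, C.-L.~Chai: {\em Degeneration of Abelian Varieties}, Springer, 1990.

\bibitem{fgp} P.~Frediani, A.~Ghigi, G.~P.~Pirola: {\em Fujita decomposition and Hodge loci}, arXiv:1710.03531.

\bibitem{vdg} G.~van der Geer: {\em The cohomology of the moduli space of abelian varieties}, Handbook of Moduli I, 2013; arXiv:1112.2294.

\bibitem{hain} R.~Hain: {\em Monodromy of codimension-one sub-families of universal curves}, Duke Math. J. 161 (2012); arXiv:1006.3785.

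\bibitem{jouanolou} J.-P.~Jouanolou: {\em Th\'eor\`emes de Bertini et applications}, Birkh\"auser, 1983.

\bibitem{katz} N.~Katz: {\em Exponential Sums and Differential Equations}, Princeton University Press, 1990.

\bibitem{king} A.~King: {\em Moduli of representations of finite-dimensional algebras}, Quart. J. Math. 45 (1994).

\bibitem{lafforgue} L.~Lafforgue: {\em Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).

\bibitem{lw} M.~Luo, T.~Watanabe: {\em Monodromy of divisors in moduli spaces of curves in positive characteristic}, arXiv:2611.36544.

\bibitem{mvw} C.~Matthews, L.~Vaserstein, B.~Weisfeiler: {\em Congruence properties of Zariski-dense subgroups, I}, Proc. London Math. Soc. 48 (1984).

\bibitem{oda} T.~Oda: {\em The first de Rham cohomology group and Dieudonn\'e modules}, Ann. Sci. \'Ecole Norm. Sup. 2 (1969).

\bibitem{pal} A.~P\'al: {\em The $p$-adic monodromy group of abelian varieties over global function fields of characteristic $p$}, arXiv:1512.03587.

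\bibitem{pink} R.~Pink: {\em $\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture}, J. Reine Angew. Math. 495 (1998).

\bibitem{serre} J.-P.~Serre: {\em Lectures on the Mordell--Weil Theorem}, Vieweg, 1989.

\bibitem{zarhin} Yu.~Zarhin: {\em Abelian varieties over fields of finite characteristic}, Cent. Eur. J. Math. 12 (2014).

\end{thebibliography}

\end{document}
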